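\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\def\QQ{\mathbb{Q}}
\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\ZZ{\mathbb{Z}}
\def\Aff{\mathbb{A}}
\def\OO{\mathcal{O}}
\def\Br{\operatorname{Br}}
\def\Pic{\operatorname{Pic}}
\def\CH{\operatorname{CH}}
\def\inv{\operatorname{inv}}
\def\Div{\operatorname{div}}

\begin{document}

\title{Weak approximation on diagonal cubic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every nonzero rational number $a$ we prove that the Brauer--Manin obstruction is the only obstruction to weak approximation on the surface $x^3+y^3+z^3=aw^3$. For any diagonal cubic surface with a rational point over a number field, we show that an adelic point is a limit of rational points if and only if its local rational equivalence classes come from a global zero-cycle. Both results rest on a geometric theorem: if a universal torsor over a diagonal cubic surface has a rational point, then its projection to the surface factors rationally through an affine space. By the same method, every smooth complex cubic hypersurface $f(x,y,z)+G(u_1,\ldots,u_m)=0$ with $m\geq1$ is retract rational. This includes the Fermat cubics of all dimensions $\geq 2$.
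\end{abstract}

\maketitle

\section{Introduction}

This paper is about the closure of the set of rational points of a cubic surface. Colliot-Th\'el\`ene and Sansuc conjectured in 1979 that the rational points of a smooth projective geometrically rational surface over a number field are dense in its Brauer--Manin set (see \cite[Conjecture 1.1]{HW}). Our first aim is to prove this for the surfaces
$$S_a:\ x^3+y^3+z^3=aw^3 .$$

\begin{theorem}\label{cubes}
For every $a\in\QQ^*$ the set $S_a(\QQ)$ is dense in $S_a(\mathbf{A}_{\QQ})^{\Br}$.
\end{theorem}

For a general diagonal cubic surface with a rational point we reduce the conjecture to its analogue for zero-cycles. We prove the required statement on zero-cycles only for the surfaces $S_a$ with $a\in\QQ^*$.

\begin{theorem}\label{diag}
Let $S$ be a smooth diagonal cubic surface over a number field $k$, with $S(k)\neq\emptyset$. An adelic point $(P_v)$ lies in the closure of $S(k)$ if and only if there is a zero-cycle on $S$ which is rationally equivalent to $P_v$ over $k_v$ for every place $v$.
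\end{theorem}

Our second aim is to construct rational parametrizations. A variety is \textit{retract rational} if its identity map factors as a composite of rational maps through an affine space.

\begin{theorem}\label{param}
Let $S$ be a smooth diagonal cubic surface over a field $k$ of characteristic zero, and let $\pi:Y\to S$ be a universal torsor with $Y(k)\neq\emptyset$. Then $\pi$ is a composite of rational maps $Y\dashrightarrow\Aff^{10}\dashrightarrow S$ over $k$. If $S=S_a$ with $a\in k^*$, then $Y$ is retract rational.
\end{theorem}

\begin{theorem}\label{retract}
Every smooth complex cubic hypersurface with equation $f(x,y,z)+G(u_1,\ldots,u_m)=0$, $m\geq1$, is retract rational.
\end{theorem}

Weak approximation on cubic surfaces has been studied for over sixty years. Swinnerton-Dyer \cite{SD62} found the first counterexample, and Manin \cite{Manin} explained such examples by the Brauer group. Cassels \cite{Cassels} and Heath-Brown \cite{HB} showed that cubic reciprocity restricts the points of $S_3$ and $S_2$. Colliot-Th\'el\`ene and Wittenberg \cite{CW} studied the obstruction on all $S_a$. Salberger and Skorobogatov \cite{SS} proved the conjecture for quartic del Pezzo surfaces with a rational point, and so for cubic surfaces with a rational line. If $a$ is not a cube, then $S_a$ has Picard rank one and their result does not apply. The closest earlier work is Swinnerton-Dyer's paper \cite{SD01}. He described the adelic closure of an $R$-equivalence class by local sets that can be computed for any given surface, and he verified the conjecture for particular surfaces by searching for points in them.

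The geometric question also goes back to Colliot-Th\'el\`ene and Sansuc, who asked whether a universal torsor over a geometrically rational surface is rational once it has a rational point \cite[\S2.8]{CS87}. Tschinkel and Zhang \cite{TZ} recently proved this for quartic del Pezzo surfaces. In degrees one and two even retract rationality can fail \cite{irr}. The paper \cite{TZ} also gives examples of stably rational smooth cubics in every dimension $\geq3$, whereas a very general cubic threefold is not stably rational \cite{EFS}. Colliot-Th\'el\`ene \cite{CT17} proved universal $\CH_0$-triviality for smooth complex cubics that are sums of forms in disjoint sets of at most three variables. Theorem \ref{retract} strengthens this conclusion and allows $G$ to be arbitrary.

Our method is to approximate a zero-cycle containing the given point, and then to remove the other points one at a time. Lowering degrees by residual intersection is an idea of Cassels and Coray \cite{Coray}. Tangency conditions at a closed point of degree four were used by Alexeev and Schreieder \cite{AS} to produce a rational point. Here we must also control where the resulting point lies.

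The paper is arranged as follows. Section 2 deals with chords and tangents. In Section 3 we remove points from a zero-cycle, and in Section 4 we obtain suitable zero-cycles from a rational equivalence. Theorems \ref{param} and \ref{retract} are proved in Section 5 and Theorem \ref{diag} in Section 6. In Section 7 we construct zero-cycles on $S_a$ from determinantal representations of plane sections and deduce Theorem \ref{cubes}.

\section{Geometry of chords and tangents}

All fields have characteristic zero, and $\omega$ is a primitive cube root of unity. In Sections 2--4 we fix a field of Laurent series $\Omega=K((s))$ and a dense subfield $E\subset\Omega$. Topological terms refer to the $s$-adic topology, and ``general'' refers to the Zariski topology. The implicit function theorem holds over $\Omega$. In particular, a nonempty open set of $\Omega$-points of a smooth integral variety is Zariski dense.

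Let $X\subset\PP^n$, $n\geq3$, be a smooth cubic hypersurface over $E$ with equation $F=0$ and with $X(E)\neq\emptyset$. We use the composition of points described in \cite{Manin}. Points $P_1,P_2,P_3\in X(\Omega)$ are \textit{collinear} if $P_1+P_2+P_3$ is cut out by an $\Omega$-line not contained in $X$. If $P_1\neq P_2$ we then write $P_3=P_1\circ P_2$. A point $Q$ is a \textit{tangential} of $P$ if $P,P,Q$ are collinear. On a smooth plane section we use the group law whose origin is a geometric flex.

Call a set $\Lambda\subset X(\Omega)$ \textit{saturated} if it is closed, and if $P_3\in\Lambda$ whenever $P_1,P_2,P_3$ are collinear and $P_1,P_2\in\Lambda$. Let $\Lambda_0$ be the closure of $X(E)$ and put
$$\Lambda_{r+1}=\{P\in X(\Omega):\ \mbox{all tangentials of $P$ lie in }\Lambda_r\}.$$
These sets are stable under the linear automorphisms of $X$ defined over $E$.

\begin{lemma}\label{sat}
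Every $\Lambda_r$ is saturated, and $\Lambda_r\subset\Lambda_{r+1}$.
\end{lemma}

\begin{proof}
A chord or tangent at points of $\Lambda_0$ is a limit of $E$-rational chords or tangents at $E$-points. So $\Lambda_0$ is saturated.

Assume that $\Lambda_r$ is saturated. Then $\Lambda_r\subset\Lambda_{r+1}$. The set $\Lambda_{r+1}$ is closed, because a tangent line at a limit of points is a limit of tangent lines at these points. Let $P_1,P_2,P_3$ be collinear with $P_1,P_2\in\Lambda_{r+1}$. If $P_1=P_2$ then $P_3\in\Lambda_r$, so we may assume that the three points are distinct. A general plane through their line cuts out a smooth cubic. On it the points $-2P_1,-2P_2,-2P_3$ are collinear and the first two lie in $\Lambda_r$. Hence so does the third. These planes give a dense set of tangent lines at $P_3$. Since $\Lambda_r$ is closed, $P_3\in\Lambda_{r+1}$.
\end{proof}

The next proposition is the only place in Sections 2--4 where the equation is special.

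\begin{proposition}\label{half}
Assume that $\omega\in E$ and that
$$F=f(x,y,z)+G(u),\qquad f=c_1x^3+c_2y^3+c_3z^3+c_0xyz,$$
where $u$ stands for the remaining variables. There is a dense Zariski open set $U\subset X$, defined over the field generated by $\omega$ and the coefficients of $F$, such that $\Lambda_r\cap U(\Omega)\subset\Lambda_0$ for all $r$.
\end{proposition}

\begin{proof}
The curve $f=0$ is smooth, so $c_1c_2c_3\neq0$. For cube roots of unity $\zeta_i$ with product $1$, let $[\zeta_1,\zeta_2,\zeta_3]$ be the automorphism that multiplies $x,y,z$ by $\zeta_1,\zeta_2,\zeta_3$.

Let $\tau=[\omega,\omega^2,1]$ and $R=(x,y,z,u)\in X$. The plane spanned by $(x,0,0,0)$, $(0,y,0,0)$ and $(0,0,z,u)$ meets $X$ in the curve
$$A\lambda_1^3+B\lambda_2^3+C\lambda_3^3+D\lambda_1\lambda_2\lambda_3=0,$$
where $A=c_1x^3$, $B=c_2y^3$, $D=c_0xyz$ and $C=-A-B-D$. It is smooth if $ABC(27ABC+D^3)\neq0$. This holds for general $R$, as one sees by putting $z=0$. Then $\tau$ acts on the curve without fixed points, hence as translation by a point $t$ of order $3$. Since $-R-(R+t)=-2(R+2t)$, we obtain:
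\begin{equation}\label{tau}
R\circ\tau R\ \mbox{ is a tangential of }\ \tau^2R .
\end{equation}
By symmetry this holds for all six $\tau$ with distinct entries.

For $P=(x,y,z,u)\in X$ put
$$P_1=[\omega,\omega,\omega]P,\quad P_2=[\omega^2,\omega^2,\omega^2]P,\quad Q=[1,\omega,\omega^2]P.$$
The four points lie in the plane spanned by $(0,0,0,u)$, $(x,y,z,0)$ and $(x,\omega y,\omega^2z,0)$. This plane cuts out a smooth cubic if $f(x,y,z)\neq0$ and the line through the last two points is transversal to $f=0$. The coordinates of that line are nonzero constant multiples of $yz,xz,xy$, so it is general if $P$ is. Let $U$ be the set where all these smoothness conditions hold on the whole orbit of $P$.

Let $P\in\Lambda_{r+1}\cap U(\Omega)$. Its orbit lies in $\Lambda_{r+1}$. We have $P_1=[\omega,1,\omega^2]Q$ and $P_2=[\omega^2,\omega,1]Q$, so $Q\circ P_1$ and $Q\circ P_2$ lie in $\Lambda_r$ by (\ref{tau}). On the last plane cubic $P+P_1+P_2=0$. Hence the point collinear with $Q\circ P_1$ and $Q\circ P_2$ is $2Q-P$, and it lies in $\Lambda_r$. So does $-2Q$. Since $2Q-P,\ -2Q,\ P$ are collinear, $P\in\Lambda_r$. We conclude by descending induction.
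\end{proof}

\section{Approximation of zero-cycles versus approximation of points}

\begin{definition}{\rm
Let $B$ be an \'etale $\Omega$-algebra. A point $\xi\in X(B)$ is \textit{approximable} if every neighbourhood of $\xi$ contains a point of $X(B_0)$ for some $E$-subalgebra $B_0\subset B$ with $B_0\otimes_E\Omega=B$. The algebra $B_0$ may depend on the neighbourhood. The \textit{degree} of $\xi$ is $\dim_\Omega B$.}
\end{definition}

The approximable points form a closed subset of $X(B)$, which is $\Lambda_0$ for $B=\Omega$. If $\xi$ and $\xi'$ are approximable, so is $(\xi,\xi')\in X(B\times B')$. Each $B_0$ is dense in $B$. By Krasner's lemma a finite \'etale family is locally constant over the $\Omega$-points of its base. So in a finite \'etale family mapping to $X$, a fibre which is a limit of fibres defined over $E$ is approximable.

\begin{lemma}\label{general}
The set $\Lambda_0$ is open. Moreover, let $\xi=(\xi_1,\ldots,\xi_m)\in X(B)$, where $B=\prod B_i$. Then every dense Zariski open subset of the Weil restriction $R_{B/\Omega}X$ contains points $\xi'$ arbitrarily close to $\xi$ with the following property: whenever a subfamily $(\xi_i)_{i\in I}$ is approximable, so is $(\xi'_i)_{i\in I}$.
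\end{lemma}

\begin{proof}
There is a dominant rational map $\psi:\Aff^N\dashrightarrow X$ over $E$ \cite{Ko02}. Choose $b\in B^N$ so that, at every geometric point of $B$, the line through $\psi(b)$ and $\xi$ meets $X$ in three distinct points. For $b'$ near $b$ put
\begin{equation}\label{move}
\xi'=\psi(b')\circ(\psi(b)\circ\xi).
\end{equation}
The map $b'\mapsto\xi'$ is dominant and sends $b$ to $\xi$. It preserves approximability of subfamilies, since the corresponding components of $b$ and $b'$ can be approximated in any $B_0$. For $B=\Omega$ we may choose $b$ where $\psi$ is smooth. Then the points $\xi'$ fill a neighbourhood of $\xi$, so $\Lambda_0$ is open.
\end{proof}

We now describe the curves used to lower the degree. Write $F(\cdot,\cdot,\cdot)$ for the symmetric trilinear form with $F(v,v,v)=F(v)$. Let $v_i$ be finitely many nonzero vectors with $F(v_i)=0$, and let $L_i=F(v_i,v_i,\cdot)$ be the equation of the tangent hyperplane at $v_i$. For distinct scalars $\alpha_i$, scalars $\lambda_i$ and a vector $e$ put
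\begin{equation}\label{curve}
\gamma(t)=e+\sum_i\frac{\lambda_iv_i}{t-\alpha_i}.
\end{equation}
Let $M$ be the matrix with $M_{ii}=0$ and $M_{ij}=L_i(v_j)/(\alpha_i-\alpha_j)$ for $i\neq j$. Expansion at $t=\alpha_i$ shows that $F(\gamma(t))$ has at most simple poles if
\begin{equation}\label{lin}
L_i(e)+\sum_jM_{ij}\lambda_j=0\quad\mbox{for all }i.
\end{equation}
If also $F(e)=0$, then
\begin{equation}\label{res}
F(\gamma(t))=\frac{R(t)}{\prod_i(t-\alpha_i)},
\end{equation}
where the degree of the polynomial $R$ is less than the number of the $v_i$.

This construction commutes with permutations of the indices. So suppose that the $v_i$ and $\alpha_i$ are the conjugates of a vector and a scalar over an \'etale algebra $B_0$, and that $e$ is defined over the ground field. Then (\ref{lin}) is a linear system over the ground field for an unknown $\lambda\in B_0$, and each solution gives $\gamma$ and $R$ over the ground field.

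\begin{proposition}\label{remove}
Let $P_0\in X(\Omega)$ and $P_1,\ldots,P_d\in\Lambda_0$. If $(P_0,\ldots,P_d)\in X(\Omega^{d+1})$ is approximable, then $P_0\in\Lambda_d$.
\end{proposition}

\begin{proof}
We use induction on $d$, the case $d=0$ being the definition. Since $\Lambda_d$ is closed, Lemma \ref{general} allows us to assume that $(P_0,\ldots,P_d)$ is general. Represent $P_i$ by $v_i$. Take a general tangent line at $P_d$, and let $e$ represent its third point on $X$, which lies in $\Lambda_0$. Put $\alpha_d=0$ and
$$\alpha_i=-\frac{L_i(v_d)}{L_i(e)},\qquad w_i=e+\frac{v_d}{\alpha_i}\qquad(i<d).$$
Thus $w_i$ is the point where the line meets the tangent hyperplane at $P_i$.

\smallskip
\textit{Step 1: general position.} We check that the following open conditions are nonempty on the irreducible variety of all choices of points and line:
$$L_i(v_j)\neq0\ (i\neq j),\quad e\notin\Omega v_d,\quad \alpha_0,\ldots,\alpha_d\mbox{ finite and distinct},$$
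$$F(w_i)F(v_i,w_i,w_i)\neq0\ (i<d),\quad \det M\neq0.$$
No polar quadric contains $X$, so $\alpha(v)=-F(v,v,v_d)/F(v,v,e)$ is a nonconstant function on $X$. This gives the condition on the $\alpha_i$. Also $F(w_i)\neq0$, since the line meets $X$ only in $v_d$ and $e$. The form $F(v_i,w,w)$ on $L_i=0$ is the second fundamental form at $P_i$. It is nonzero for general $P_i$ and has $v_i$ in its kernel. Since $w_i$ is a general point of $L_i=L_d=0$, we get $F(v_i,w_i,w_i)\neq0$.

For $d=1$ the determinant is $-M_{01}M_{10}\neq0$. For $d=2$ it is a nonzero multiple of
$$L_0(v_1)L_1(v_2)L_2(v_0)-L_0(v_2)L_2(v_1)L_1(v_0).$$
This expression is nonzero when $P_2\neq P_0$ is a tangential of $P_0$ and $P_1$ is general, hence for general triples. For $d\geq3$ we may assume inductively that the submatrix $M'$ with indices $2,\ldots,d$ is invertible. A geometric component $D$ of a general fibre of $\alpha$ is a nonlinear divisor on $X$, so it spans at least a hyperplane. The Gauss map of $X$ is finite, so $D$ is not contained in the tangent hyperplane at its general point. At a general pair $P_0,P_1\in D$, the function $(\alpha_0-\alpha_1)^2\det M$ therefore takes the value $L_0(v_1)L_1(v_0)\det M'\neq0$. So $\det M$ is not identically zero.

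\smallskip
\textit{Step 2: deforming the line.} Put $\lambda_d=1$ and $\lambda_i=\varepsilon$ for $i<d$. For $\varepsilon=0$ the equations (\ref{lin}) read
$$L_d(e)=0,\qquad L_i(e)+L_i(v_d)/\alpha_i=0\quad(i<d),$$
and they are satisfied. The first has nonzero differential in $e$ along $F(e)=0$, since our line is transversal to $X$ at $e$. The $i$th has nonzero derivative in $\alpha_i$. Hence for small $\varepsilon$ there are solutions $e(\varepsilon)$, $\alpha_i(\varepsilon)$ of (\ref{lin}), analytic in $\varepsilon$, with $F(e(\varepsilon))=0$ and $\alpha_d=0$. The point $e(\varepsilon)$ stays in the open set $\Lambda_0$, and $M$ stays invertible.

Substitute $t=\alpha_i(\varepsilon)+\varepsilon u$ in (\ref{curve}), where $i<d$. Then $\gamma(t)=v_i/u+w_i+O(\varepsilon)$ and
$$F(\gamma(t))=F(w_i)+3F(v_i,w_i,w_i)/u+O(\varepsilon).$$
The main term has a simple zero $u_i\neq0$. So for small $\varepsilon\neq0$ the polynomial $R$ in (\ref{res}) has $d$ simple roots $t_0,\ldots,t_{d-1}\in\Omega$, none of them a pole of $\gamma$. These are all its roots, since $\deg R\leq d$. As $\varepsilon\to0$, the point $\gamma(t_i)$ tends to $Q_i=v_i/u_i+w_i$, the tangential of $P_i$ on the line through $w_i$.

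\smallskip
\textit{Step 3: approximation.} Fix a small $\varepsilon\neq0$. Approximate $(v_i)$ by a zero of $F$ over some $B_0$, approximate $(\alpha_i(\varepsilon))$ by an element of $B_0$, and approximate $e(\varepsilon)$ by a zero of $F$ over $E$. Since $M$ is invertible, (\ref{lin}) has a solution in $B_0$ close to $(\lambda_i)$. We obtain a curve and a polynomial over $E$ close to $\gamma$ and $R$. Thus $(\gamma(t_0),\ldots,\gamma(t_{d-1}))$ is approximable, and so is its limit $(Q_0,\ldots,Q_{d-1})$.

We have $Q_i\in\Lambda_0$ for $i\geq1$, so $Q_0\in\Lambda_{d-1}$ by induction. As the tangent line at $P_d$ varies, the lines $P_0w_0$ run through a dense set of tangent lines at $P_0$. Hence $P_0\in\Lambda_d$.
\end{proof}

\begin{corollary}\label{free}
Let $\varphi:\PP^1\to X_\Omega$ be a morphism of degree $m\geq1$ with $H^1(\varphi^*T_X)=0$. If $\varphi(\PP^1(\Omega))$ meets $\Lambda_0$, then it is contained in $\Lambda_{3m-1}$.
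\end{corollary}

\begin{proof}
Let $\varphi$ be given by a vector $v$ of binary forms of degree $m$. The kernel of $F(v,v,\cdot):\OO(m)^{n+1}\to\OO(3m)$ is an extension of $\varphi^*T_X$ by $\OO$. So the map $v\mapsto F(v)$ to binary forms of degree $3m$ is a submersion at $v$.

Given $t_0\in\PP^1(\Omega)$, choose distinct further points $t_1,\ldots,t_{3m-1}$ in the open set $\varphi^{-1}(\Lambda_0)$. Let $g$ be a form with these $3m$ roots. There are $v_\varepsilon\to v$ with $F(v_\varepsilon)=\varepsilon g$. Approximating the coefficients of $v_\varepsilon$ in $E$ shows that $(v_\varepsilon(t_i))_i$ is approximable for small $\varepsilon\neq0$. Hence so is $(\varphi(t_i))_i$, and Proposition \ref{remove} applies.
\end{proof}

\section{Rational equivalence and complete intersections}

In this section $X=S$ is a surface, and $P\in S(\Omega)$ is rationally equivalent on $S_\Omega$ to a point $O\in S(E)$.

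\begin{lemma}\label{stable}
There is an approximable point $\xi$ such that $(P,\xi)$ is approximable.
\end{lemma}

\begin{proof}
Let $\mathcal{Z}$ be the free abelian group on the isomorphism classes of pairs $(\Omega',\eta)$, where $\Omega'/\Omega$ is a finite field extension and $\eta\in S(\Omega')$. Its effective elements are the points of $S$ over \'etale algebras. Let $\mathcal{Z}'$ be the subgroup generated by the approximable ones. It suffices to show that $P-O\in\mathcal{Z}'$, for then $P+\xi=O+\xi'$ with $\xi,\xi'$ approximable.

Let $C$ be a smooth connected projective curve over $\Omega$, let $g:C\to S_\Omega$ be a morphism, and let $f\in\Omega(C)^*$. We claim that
\begin{equation}\label{princ}
\sum_{c\in C}\operatorname{ord}_c(f)\,(\Omega(c),g(c))\in\mathcal{Z}'.
\end{equation}
By Riemann--Roch and Bertini, $f$ is a product of functions with simple zeros and poles. So we may assume that $f$ is such a function.

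Embed $C$ in $S_\Omega\times\PP^N$, with first component $g$. By Bertini's theorem on the blow-up of $C$, a general set of $N+1$ hypersurfaces of large degree through $C$ cuts out a nodal curve $D=C\cup C'$, where $C'$ is smooth and misses $\Div f$. Let $\widetilde D=C\sqcup C'$. For large $l$ choose a section $H$ of $\OO_D(l)$ which vanishes at the nodes and at the poles of $f$, does not vanish at the zeros of $f$, and has only simple zeros on $\widetilde D$. Let $H'$ be equal to $fH$ on $C$ and to $H$ on $C'$. It vanishes over the nodes, so it is also a section of $\OO_D(l)$. Its zeros on $\widetilde D$ are simple, and $\Div_{\widetilde D}H'-\Div_{\widetilde D}H=\Div f$.

For large $l$ all sections of $\OO_D(l)$ extend to $S_\Omega\times\PP^N$. Take a section $H_1$ which vanishes at no node. For small $\varepsilon\neq0$ the zero scheme of $H+\varepsilon H_1$ on $D$ is a reduced complete intersection in $S_\Omega\times\PP^N$. It is approximable, since its equations can be approximated over $E$. Its limit on $\widetilde D$ is $\Div_{\widetilde D}H$, which is therefore approximable. The same holds for $H'$. This proves (\ref{princ}).

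Consider the push-forward from $\mathcal{Z}$ to the group of zero-cycles on $S_\Omega$. Its kernel is generated by the elements $(\Omega',\eta)-[\Omega':\Omega(\eta)]\,(\Omega(\eta),\eta)$. These have the form (\ref{princ}), with $C=\PP^1_{\Omega(\eta)}$, with $g$ constant, and with $f$ a polynomial defining $\Omega'$. Hence the kernel of $\mathcal{Z}\to\CH_0(S_\Omega)$ lies in $\mathcal{Z}'$.
\end{proof}

Next we exchange $\xi$ for points of $\Lambda_0$.

\begin{proposition}\label{depth}
The point $P$ lies in $\Lambda_r$ for some $r$.
\end{proposition}

\begin{proof}
We start with an observation. Let $\Gamma=\Gamma_1\sqcup\Gamma_2$ be the reduced finite base scheme of a pencil in $|\OO_S(m)|$. If $\Gamma_1$ is approximable and imposes independent conditions on forms of degree $m$, then $\Gamma_2$ is approximable. Indeed, a close approximation of $\Gamma_1$ lies on a nearby pencil defined over $E$, whose remaining base points approximate $\Gamma_2$.

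Take $\xi$ as in Lemma \ref{stable}, of degree $d$. Choose $m\geq2$ with $3m\geq d+2$, and put $N=h^0(\OO_S(m))$ and $r=N-3-d$. Then
$$r+1\geq N-3m=h^0(\OO_S(m-1)).$$
Choose $P_1,\ldots,P_r\in\Lambda_0$. By Lemma \ref{general}, and since $\Lambda_r$ is closed, we may assume that $(P,P_1,\ldots,P_r,\xi)$ consists of $N-2$ general geometric points.

Such points impose independent conditions in degree $m$, and the pencil through them has a reduced finite base scheme $\Gamma$. Indeed, this is an open condition, and it holds for a suitable set of $N-2$ base points of a general pencil. Let $\eta$ be the rest of $\Gamma$. By the observation $\eta$ is approximable, and hence so is $(\xi,\eta)$.

The scheme $\Gamma$ is a complete intersection of type $(3,m,m)$ in $\PP^3$. By the Cayley--Bacharach theorem \cite[Theorem CB7]{EGH}, the failure of $(\xi,\eta)$ to impose independent conditions in degree $m$ equals the dimension of the space of forms of degree $m-1$ vanishing at $P,P_1,\ldots,P_r$, modulo those vanishing on $\Gamma$. This is zero, since these points are general and $r+1\geq h^0(\OO_S(m-1))$. By the observation $(P,P_1,\ldots,P_r)$ is approximable. Now apply Proposition \ref{remove}.
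\end{proof}

\section{Rational parametrizations}

Let $Y$ be a geometrically integral variety of dimension $m$ over $k$, and let $K=k(Y)$. Then $Y$ is birational to a hypersurface $Y_0\subset\Aff^{m+1}$. Let $A$ be the local ring of $\Aff^{m+1}$ at the generic point of $Y_0$. By Cohen's structure theorem its completion is $k$-isomorphic to $K[[s]]$. We take
$$E=k(\Aff^{m+1}),\qquad\Omega=K((s)).$$
A morphism $\pi:Y\to X$ over $k$ is a point $P\in X(K)\subset X(\Omega)$. If $P\in\Lambda_0$, then some point of $X(E)=X(A)$ reduces to $P$. This is a rational map $\varphi:\Aff^{m+1}\dashrightarrow X$ whose restriction to $Y_0$ is $\pi$.

\begin{proof}[Proof of Theorem \ref{retract}]
Complex cubic surfaces are rational, so let $n\geq4$. Put $f$ in Hesse form. Take $Y=X$ and $\pi$ the identity. The generic point $P$ lies in $U$. By Proposition \ref{half} it suffices to prove that $P\in\Lambda_9$.

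Choose a complex line $\ell\subset X$. It meets the tangent hyperplane at $P$ in a point $Q\in\ell(\Omega)\subset\Lambda_0$. The plane through $\ell$ and $P$ meets $X$ in $\ell$ and a smooth conic, so the line $PQ$ is not contained in $X$. The tangent hyperplane section at $P$ is geometrically integral and has multiplicity two at $P$. Hence the lines on $X$ through $P$ have codimension two among the tangent lines at $P$.

It follows that the plane through $Q$ and a general tangent line at $P$ cuts out a cubic with a double point at $P$ and with no line through $P$. Projection from $P$ parametrizes this cubic by $\PP^1_\Omega$. It is a free curve, because it passes through the generic point of $X$ \cite[II.3.11]{Ko96}. By Corollary \ref{free}, the tangential of $P$ on our tangent line lies in $\Lambda_8$. These lines are dense, so $P\in\Lambda_9$.
\end{proof}

We recall some facts from \cite{CS87}. Let $S$ be a smooth cubic surface over $k$ and $O\in S(k)$. Let $T$ be the torus with character group $\Pic S_{\overline k}$. There is a unique universal torsor $\pi:Y\to S$ under $T$ whose fibre over $O$ is trivial, and $\dim Y=9$. For every field $K\supset k$, the classes of the fibres define a homomorphism
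$$\theta:\CH_0(S_K)\longrightarrow H^1(K,T),$$
compatible with field extensions and norms. A point $P\in S(K)$ lifts to $Y(K)$ if and only if $\theta(P)=0$. If $S_K$ is rational, then $H^1(K,T)=0$. We need the following result of Colliot-Th\'el\`ene \cite[Proposition 4]{CT83}, which builds on \cite{CS81}.

\begin{theorem}\label{inj}
For every field $K\supset k$, the map $\theta$ is injective on classes of degree zero.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{param}]
Let $O$ be the image of a point of $Y(k)$, and let $P\in S(K)$ be given by $\pi$. Then $\theta(P)=0$, so $P$ is rationally equivalent to $O$ by Theorem \ref{inj}. If $\omega\in k$, then $P\in\Lambda_0$ by Propositions \ref{depth} and \ref{half}.

If $\omega\notin k$, then $\omega\notin\Omega$. We apply the two propositions over $E(\omega)\subset\Omega(\omega)$ to the point $P_1=[\omega,\omega,\omega]P$, which is rationally equivalent to $[\omega,\omega,\omega]O$. So $P_1$ is a limit of points $Q\in S(E(\omega))$. Then $P=P_1\circ\overline{P_1}$ is the limit of the points $Q\circ\overline Q\in S(E)$. In both cases we obtain $\varphi:\Aff^{10}\dashrightarrow S$ extending $\pi$.

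The domain $W$ of $\varphi$ has complement of codimension at least two. So $W_{\overline k}$ has only constant units and trivial Picard group, and $H^1(W,T)=H^1(k,T)$. The class of $\varphi^*Y$ in this group dies over $K$, because $P$ lifts to $Y(K)$. Since $Y$ has a smooth $k$-point, the class is zero. Thus $\varphi$ lifts to a point of $Y(A)$. Its reduction differs from the generic point of $Y$ by an element of $T(K)$.

For $S=S_a$ the torus $T$ is split by $k(\omega,\sqrt[3]{a})$, whose Galois group has cyclic Sylow subgroups. By the theorem of Endo and Miyata (see \cite{CS77}), $T$ is the quotient of a quasi-trivial torus by a direct factor of a quasi-trivial torus. So $T(A)\to T(K)$ is surjective. We can therefore choose the lift $\Aff^{10}\dashrightarrow Y$ to extend the birational map $Y_0\dashrightarrow Y$.
\end{proof}

\begin{remark}{\rm
Over a number field $\theta(S(k))$ is finite \cite{CS87}, and $T(k)$ is Zariski dense in $T$. So, outside a curve, the rational points of a diagonal cubic surface are the values of finitely many rational maps $\Aff^{10}\dashrightarrow S$ at rational arguments.}
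\end{remark}

\section{Rational points and zero-cycles on diagonal surfaces}

Let $S$ be a smooth diagonal cubic surface over $k$ and $O\in S(k)$. Over an \'etale algebra of degree $27$, given by three cube roots, $S$ becomes the Fermat surface, which is rational. So $H^1(K,T)$ is killed by $27$ for every $K\supset k$. For $S=S_a$ it is killed by $3$.

\begin{lemma}\label{points}
We have $\theta(S(k))=\theta(\CH_0(S))$.
\end{lemma}

\begin{proof}
Put $\Theta=\theta(S(k))$, and let $h\in\CH_0(S)$ be the class cut out by a line. By (\ref{move}), every nonempty fibre of $\theta$ on $S(k)$ is Zariski dense. Drawing chords, we see that $\theta(h)-\vartheta-\vartheta'\in\Theta$ for $\vartheta,\vartheta'\in\Theta$. Since $0\in\Theta$, the set $\Theta$ contains $\theta(h)$ and is closed under addition. It is therefore a subgroup.

Let $z$ be a closed point of degree $d\geq2$, and assume that all closed points of smaller degree map into $\Theta$. We use the curves (\ref{curve}), where the $v_i$ are the conjugates of a vector representing $z$, and the $\alpha_i$ are those of a primitive element of $k(z)$. Let $p(t)$ be its minimal polynomial. Let $e_0$ represent a point of $S(k)$ with $L_i(e_0)\neq0$. The system (\ref{lin}) with $e=\mu e_0$ consists of $d$ homogeneous linear equations for $(\mu,\lambda)\in k\times k(z)$. It has a nonzero solution, and necessarily $\lambda\neq0$. The resulting morphism $\gamma:\PP^1\to\PP^3$ maps the closed point $p=0$ to $z$.

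If its image lies in $S$, then $z$ is rationally equivalent to $d$ times a rational point. Otherwise $F(p\gamma)=p^2R$ with $R\neq0$ and $\deg R<d$. The curve then meets $S$ in $2z$ and in closed points of degree less than $d$, and this cycle is a multiple of $h$. In both cases $2\theta(z)\in\Theta$. Since $\theta(z)$ has odd order, $\theta(z)\in\Theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{diag}]
The map $\theta$ is locally constant on $S(k_v)$ and vanishes identically for almost all $v$. So a rational point sufficiently close to $(P_v)$ has the same image as $P_v$ for all $v$. By Theorem \ref{inj} the condition is necessary.

Conversely, let $z$ be a zero-cycle as in the statement. By Lemma \ref{points} there is a rational point with image $\theta(z)$. Take it as the new base point $O$. Then each $P_v$ lifts to $Y(k_v)$. We move the lifts slightly, so that both maps of Theorem \ref{param} are defined on them, and apply weak approximation in $\Aff^{10}$.
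\end{proof}

\section{Determinantal representations and sums of three cubes}

Let $a>1$ be a cube-free integer, $k=\QQ(\omega)$ and $S=S_a$. We write $(a,b)$ for the class of the cyclic algebra of degree three. Let $\Sigma$ be the set of places of $k$ which divide $3a$ and at which $a$ is not a cube. At the other places $S$ is rational or has good reduction, so $\theta$ vanishes there.

We use two systems of coordinates, indexed by $\mu\in\{0,-2\}$:
$$(x_1,x_2,x_3)=\left\{\begin{array}{ll}
(z,\ y,\ x)&\mbox{if }\mu=0,\\
(x+y+z,\ \omega x+\omega^2y+z,\ \omega^2x+\omega y+z)&\mbox{if }\mu=-2.
\end{array}\right.$$
In both of them $S$ has the equation
$$x_1^3+x_2^3+x_3^3-3\mu x_1x_2x_3=(1-\mu^3)aw^3.$$
Put $g_\mu=(x_1+\mu x_2+x_3)/(\mu x_1+x_2+x_3)$ and $\mathcal{A}_\mu=(a,g_\mu)$. Explicitly,
$$g_0=\frac{x+z}{x+y},\qquad g_{-2}=\omega\,\frac{x+\omega y}{x+y}.$$
For every field $K\supset k$ in which $a$ is not a cube, $\mathcal{A}_0$ and $\mathcal{A}_{-2}$ form a basis of $\Br S_K/\Br K\cong(\ZZ/3)^2$; see \cite[\S45.3]{Manin} or the proof of \cite[Proposition 2.1]{CW}.

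For a parameter $p\neq0$ put
$$q=\frac{\mu}{p},\qquad c=\frac{p^3-1}{1-q^3},\qquad
\rho=\frac{(p-\omega)(p-\omega^2)^2}{(1-\omega q)(1-\omega^2q)^2}.$$
Let $\kappa=3\big((1-\omega)+3\mu+3\mu^2+(1-\omega^2)\mu^3\big)$. This constant equals $3(1-\omega)$ or $27\omega^2$.

\begin{lemma}\label{det}
Let $K\supset k$ be a field in which $a$ is not a cube, and let $p\in K^*$ satisfy $p^3\neq1$ and $q^3\neq1$. If $c$ is a norm from $K(\sqrt[3]a)$, then $S_K$ has an effective zero-cycle $D$ of degree three with
$$\mathcal{A}_\mu(D)=(a,\kappa\rho).$$
If $\mu=0$, then in addition $\mathcal{A}_{-2}(D)=0$.
\end{lemma}

\begin{proof}
The plane $x_3=-px_1-qx_2$ meets $S$ in the smooth cubic
$$C:\ (1-p^3)x_1^3+(1-q^3)x_2^3=(1-\mu^3)aw^3.$$
On $C$ the function $g_\mu$ is a constant multiple of $(x_1-qx_2)/(px_1-x_2)$.

Since $c$ is a norm, there are $3\times3$ matrices $i,j$ over $K$ with $i^3=a$, $j^3=c$ and $i^{-1}ji=\omega j$. For $b\in K[j]$ put $b^\sigma=i^{-1}bi$, so that $\det b$ is the norm of $b$. Let
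$$H(x_1,x_2)=(x_2-x_1j)(p-j)^{-1},\qquad N=Hi^{-1}.$$
Then
$$\det(w-N)=w^3-\frac{x_2^3-cx_1^3}{a(p^3-c)}=w^3-\frac{(1-p^3)x_1^3+(1-q^3)x_2^3}{a(1-\mu^3)}.$$
So $w-N$ is a determinantal representation of $C$. Its cokernel is a line bundle $\mathcal{L}$ of degree three on $C$, with space of sections $K^3$ \cite{Beauville}. Let $D$ be the divisor of a nonzero section $v$.

Under the projection $(x_1:x_2)$ to $\PP^1$, the map $v:\OO_C\to\mathcal{L}$ becomes the map $\OO\oplus\OO(-1)\oplus\OO(-2)\to\OO^3$ with determinant
$$\Delta(x_1,x_2)=\det(v,Nv,N^2v).$$
Hence $\Delta$ defines the image of $D$ in $\PP^1$. It follows that $g_\mu(D)$ equals $\Delta(q,1)/\Delta(1,p)$ up to a cube, provided both values are nonzero.

Identify $K^3$ with the field $L=K(i)$. Then $\det(v,i^{-1}v,i^{-2}v)=\delta N_{L/K}(v)$ for a constant $\delta\neq0$. If $H(x_1,x_2)=b/b^\sigma$ with $b\in K[j]^*$, then $N=bi^{-1}b^{-1}$, and
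\begin{equation}\label{Delta}
\Delta(x_1,x_2)=\delta\,\det(b)\,N_{L/K}(b^{-1}v).
\end{equation}
At $(1,p)$ we take $b=1$. At $(q,1)$ we must solve $(p-j)b=(1-qj)b^\sigma$. With $A_m=p-\omega^m$ and $B_m=1-\omega^mq$, a solution is
$$b=A_1A_2+B_0A_2\,j+B_0B_1\,j^2.$$
We have $\det(b_0+b_1j+b_2j^2)=b_0^3+cb_1^3+c^2b_2^3-3cb_0b_1b_2$ and $c=A_0A_1A_2/B_0B_1B_2$. Therefore
$$\det b=\rho\cdot\Big(\sum_{m\in\ZZ/3}A_m^2A_{m+1}B_mB_{m+1}^2-3(p^3-1)(1-q^3)\Big).$$
The term with $m=0$ is
$$\big(p^3-(2+\omega)p^2+(1+2\omega)p-\omega\big)\big(1-(1+2\omega)q+\omega(2+\omega)q^2-\omega^2q^3\big).$$
The other two arise from it by the substitutions $(p,q)\mapsto(\omega^{-m}p,\omega^mq)$. So the sum retains only the monomials $p^rq^s$ with $r\equiv s\pmod 3$, and equals
$$3(p^3+q^3-\omega+3\mu+3\mu^2-\omega^2\mu^3).$$
Thus $\det b=\kappa\rho\neq0$. By (\ref{Delta}), $g_\mu(D)$ equals $\kappa\rho$ up to a norm from $L$.

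If $\mu=0$, then $x+\omega y=\omega x_2-px_1$ on $C$. So $g_{-2}(D)$ equals $\Delta(\omega,p)/\Delta(1,p)$ up to a cube. At $(\omega,p)$ we take $b=(p-j)^{-1}$, whose determinant is $1$.
\end{proof}

\begin{lemma}\label{local}
For each $v\in\Sigma$ there are a finite extension $K/k_v$, an element $p\in K$ with $p^3\notin\{0,1,-8\}$, and a nonzero $\nu\in\frac13\ZZ/\ZZ$ such that
$$\inv(a,p-\omega^m)=m\nu,\qquad\inv(a,p+2\omega^m)=0\qquad(m=0,1,2).$$
\end{lemma}

\begin{proof}
Suppose first that $v\nmid3$. Then $v(a)$ is prime to $3$. So in an unramified extension, the symbol of $a$ with a unit detects the cubic character of its residue. The residues of the $\omega^m$ are distinct from each other and from those of the $-2\omega^m$. By Weil's bound, a large extension of the residue field contains an element $p\neq0$ for which each $p-\omega^m$ has cubic character $\omega^m$ and each $p+2\omega^m$ is a nonzero cube. We lift this element.

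Now let $v\mid3$ and $K=k_v=\QQ_3(\omega)$. Since $a\in\QQ_3$, we have $(a,\overline b)=-(a,b)$. In particular $(a,b)=0$ for $b\in\QQ_3^*$. So it suffices to find a suitable $p\in\QQ_3$ with
$$(a,p-\omega)\neq0,\qquad(a,p+2\omega)=0.$$
From $(1-\omega)^2=-3\omega$ and $(1+2\omega)^2=-3$ we get $2(a,1-\omega)=(a,\omega)$ and $(a,1+2\omega)=0$. If $(a,\omega)\neq0$, then $p=28$ works, because units congruent to $1$ modulo $9$ are cubes.

The group $\QQ_3^*/\QQ_3^{*3}$ is generated by $2$ and $3$, and reciprocity gives $(2,\omega)\neq0$ and $(3,\omega)=0$ at $v$. So if $(a,\omega)=0$, then $a$ is $3^{\pm1}$ times a cube in $\QQ_3$. We take $p=4$ and use
$$4+2\omega=2(1-\omega^2),\qquad 4-\omega=(1-\omega)(3+\omega).$$
The first element has trivial symbol. The element $3+\omega$ has norm $7$, and $3$ is not a cube modulo $7$. By reciprocity $(3,3+\omega)\neq0$ at $v$.
\end{proof}

We also need the following result. It rests on Salberger's method; see \cite{CSS98}, or \cite[Theorem 1.3]{HW} and the example after it.

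\begin{theorem}\label{norm}
Let $L/k$ be a cyclic extension of number fields, let $c\in k(p)^*$, and let $V$ be a smooth projective model of $N_{L/k}(\Xi)=c(p)$. If a family of local zero-cycles $\zeta_v$ is orthogonal to $\Br V$, then for every $n\geq1$ there is a zero-cycle on $V$ whose class is congruent to $\zeta_v$ modulo $n\CH_0(V_{k_v})$ for all finite $v$.
\end{theorem}

\begin{proposition}\label{exist}
Let $m_{\mu,v}\in\frac13\ZZ/\ZZ$ be given for $\mu\in\{0,-2\}$ and $v\in\Sigma$, with $\sum_vm_{\mu,v}=0$ for both $\mu$. Then $S_k$ has a zero-cycle $z$ of degree zero with $\inv_v\mathcal{A}_\mu(z)=m_{\mu,v}$ for all $\mu$ and $v$.
\end{proposition}

\begin{proof}
Fix $\mu$. Let $V$ be as in Theorem \ref{norm}, for $L=k(\sqrt[3]a)$ and our function $c(p)$. Let $\mathcal{E}$ consist of the points $\omega^m$, together with the points $-2\omega^m$ if $\mu=-2$. These are exactly the points of $\PP^1$ where the order of $c$ is prime to $3$. Let $V^0$ be the part of the affine hypersurface lying over $\Aff^1\setminus(\mathcal{E}\cup\{0\})$. We choose $V$ to contain $V^0$.

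The generic fibre of $V$ over $\PP^1$ is birational to a Severi--Brauer surface. So every element of $\Br V$ comes from a class in $\Br k(p)$. This class has no residue outside $\mathcal{E}$, where the fibres are split. Its residues on $\mathcal{E}$ are killed by $L$, because there is a section over $L$. By Faddeev's exact sequence it is therefore a constant plus a combination of the symbols $(a,p-e)$, $e\in\mathcal{E}$.

On the other hand $(a,\rho)\in\Br V$. Indeed, if a discrete valuation of $k(V)/k$ is prime to $3$ on $\rho$, then it is centred over $\mathcal{E}$ and is prime to $3$ on $c$. Since $c$ is a norm, $a$ is then a cube in the residue field.

Let $v\in\Sigma$. The element $p$ of Lemma \ref{local} satisfies $(a,c)=0$, so it lifts to a point of $V^0(K)$. If $p'\in k_v$ is a cube of large absolute value, then $c(p')$ and all $p'-e$ are cubes, and $p'$ lifts to $V^0(k_v)$. A suitable combination of these two points is a zero-cycle $\zeta_v$ of degree zero with
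$$\inv_v(a,p-\omega^m)(\zeta_v)=-m\cdot m_{\mu,v},$$
and with invariant zero for the other $e\in\mathcal{E}$. Put $\zeta_v=0$ for $v\notin\Sigma$. Since $\sum_vm_{\mu,v}=0$, this family is orthogonal to $\Br V$. Moreover
$$\inv_v(a,\rho)(\zeta_v)=-(1+2\cdot2)\,m_{\mu,v}=m_{\mu,v}.$$

By Theorem \ref{norm} with $n=3$, there is a zero-cycle $\zeta=\sum n_t\,t$ on $V$, of degree divisible by $3$, with $\inv_v(a,\rho)(\zeta)=m_{\mu,v}$ for $v\in\Sigma$. By the moving lemma we may take its support in $V^0$. For each $t$ such that $a$ is not a cube in $k(t)$, let $D_t$ be the cycle of Lemma \ref{det}, pushed forward to $S_k$. At the other points $t$ all symbols $(a,\cdot)$ vanish, and we put $D_t=0$. The cycle $z=\sum n_tD_t$ satisfies
$$\mathcal{A}_\mu(z)=\deg(\zeta)\,(a,\kappa)+(a,\rho)(\zeta)=(a,\rho)(\zeta).$$
Subtracting a multiple of three times a rational point, we make its degree zero without changing any invariant.

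We first do this for $\mu=-2$. The invariants of $\mathcal{A}_0$ on the resulting cycle vanish outside $\Sigma$ and have sum zero. We correct them by the construction for $\mu=0$, which does not affect $\mathcal{A}_{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cubes}]
If $a$ is a cube, then $S_a$ is rational. Otherwise we may assume that $a>1$ is a cube-free integer. Let $O=(1:-1:0:0)$, and let $(P_l)$ be an adelic point over $\QQ$ orthogonal to $\Br S$. For a place $v$ of $k$ above $l$ put $m_{\mu,v}=\inv_v\mathcal{A}_\mu(P_l-O)$. These invariants vanish outside $\Sigma$. Their sum is zero, because the corestriction of $\mathcal{A}_\mu$ lies in $\Br S$. Take $z$ as in Proposition \ref{exist}.

By local duality, $H^1(k_v,T)$ is dual to $\Br S_{k_v}/\Br k_v$, compatibly with evaluation on zero-cycles of degree zero \cite{CS81}. Hence $\theta(z)=\theta(P_l)$ over every $k_v$. The push-forward $z'$ of $z$ to $S$ then satisfies $\theta(z')=2\theta(P_l)=-\theta(P_l)$ over every $\QQ_l$. By Theorem \ref{inj}, the cycle $O-z'$ is rationally equivalent to $P_l$ for all $l$. Now apply Theorem \ref{diag}.
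\end{proof}

\begin{corollary}
Let $a\not\equiv\pm4\pmod9$ be a nonzero integer and let $N\geq1$. Then $a$ is a sum of three cubes of rational numbers whose denominators are prime to $N$.
\end{corollary}

\begin{proof}
By \cite[Th\'eor\`eme 4.1]{CW}, the equation $x^3+y^3+z^3=a$ has a family of local integral solutions orthogonal to the Brauer group. Approximate it at the primes dividing $N$.
\end{proof}

\end{document}
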